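\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\RP}{{\mathbb{RP}}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\sm}{\setminus}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Vanishing ovals and rigid isotopy]{Vanishing ovals and rigid isotopy of
real plane curves with connected real part}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}

We prove that in every degree the nonsingular real plane projective curves with
connected set of real points form a single rigid isotopy class. We also prove
that every nonsingular curve with ovals has an oval which can be shrunk to a
point by a rigid isotopy.

A rigid isotopy is a path of nonsingular real curves of fixed degree \cite{Ro}.
The rigid isotopy classes are known only up to degree 6, the last two cases
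being due to V.~M.~Kharlamov \cite{Kh} and V.~V.~Nikulin \cite{Ni}. Already in
degree 5 they are not determined by the topology of the real part.
O.~Ya.~Viro \cite{Vi} asked whether at least the curves of a given odd degree
with connected real part are all rigidly isotopic. Our first result answers this
question.

I.~Itenberg \cite{It} proved that any empty oval of a sextic can be contracted
to a solitary double point. The same assertion in arbitrary degree is known as
the Itenberg--Viro conjecture, see \cite[Conjecture 28.8]{Ga}. V.~A.~Vassiliev
\cite[Problem 5A]{V15} asked whether any real algebraic hypersurface can be
joined to a trivial one by a path all of whose Morse surgeries decrease the
topological complexity. Our second result gives an affirmative answer for plane
projective curves of all degrees. It does not specify which oval vanishes, so it
does not prove the Itenberg--Viro conjecture itself.

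The results in degrees 5 and 6 depend on the periods of K3 surfaces, which are
not available in higher degrees. We work instead with the boundary of a
component of the complement of the discriminant. If no oval can vanish, then
this boundary has no convex corners other than those produced by nodes. Hence
the extrema of a generic function on the closure of the component are attained
at nodal curves, whose perturbations are described by Brusotti's theorem
\cite{Br}. Minimizing a suitable function, we find in the component a curve
which contains a conic without real points. Removing this conic lowers the
degree by 2.

\section{Main result}

{\sc Notation.} Let $V_d$ be the space of real forms of degree $d$ in $x,y,z$,
with some Euclidean norm. Let $\Sigma\subset V_d$ be the set of forms whose curve
has a singular point in $\RP^2$, including the zero form. A {\it chamber} is a
connected component of $V_d\sm\Sigma$. The forms with a pair of non-real singular
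points have codimension $\ge2$. Therefore the rigid isotopy classes of
nonsingular curves correspond to the chambers, taken up to sign.

A nonzero form is {\it reduced} if it has no multiple factors. We call it {\it
nodal} if, in addition, all its {\it real} singular points (if any) are
nondegenerate. Such a point is either a {\it crossing} or a {\it solitary node}.

Suppose that the only real singular point of a form $F$ is a solitary node. Near
$F$ the set $\Sigma$ is a smooth hypersurface. On one side of it the node turns
into a small oval, and on the other side it disappears. A chamber {\it has a
vanishing oval} if it lies on the first side for some such $F$. Moving $F$
slightly within $\Sigma$, we may assume that it has no non-real singular points
either.
\medskip

{\sc Main Theorem.} {\it Let $d\ge 1$.

1. If the curves of a chamber in $V_d$ have at least one oval, then this chamber
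has a vanishing oval.

2. Any two nonsingular real plane curves of degree $d$, whose sets of real points
are nonempty and connected, are rigidly isotopic.}
\medskip

The curves without real points form one rigid isotopy class, since the positive
forms make up a convex set. Repeated use of the theorem thus gives the following.
\medskip

{\sc Corollary.} {\it A nonsingular curve with $l$ ovals can be joined to any
nonsingular curve of the same degree without ovals by a path which crosses the
discriminant exactly $l$ times, one oval disappearing at each crossing. In
particular, if an isotopy type with ovals is realized in degree $d$, then so is
the type obtained by erasing a suitable empty oval.} \quad $\Box$
\medskip

{\bf Three examples.} The real miniversal deformations of the cusp, the tacnode
and the ordinary triple point are
\begin{equation}\label{models}
\begin{array}{ll}
A_2: & y^2-(x^3+ax+b_1),\\
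A_3: & y^2\pm(x^4+ax^2+b_1x+b_2),\\
D_4^\pm: & x^2y\pm y^3+ay^2+b_1x+b_2y+b_3.
\end{array}
\end{equation}
Chambers and vanishing ovals are defined for these families as above. Each family
is quasihomogeneous with positive weights, and the weight of $a$ is strictly less
than those of the $b_i$.
\medskip

{\sc Lemma 1.} {\it Any chamber of any of the families \eqref{models} meets the
hyperplane $a=0$ or has a vanishing oval.}
\medskip

{\it Proof.} For $A_2$ and $A_3$ a chamber is determined by the number of real
roots of the polynomial in parentheses. The numbers $0,1,2$ are realized by
$x^4+1$, $x^3+1$, $x^4-1$. If there are 3 or 4 real roots, then two neighboring
ones bound the projection of an oval, and we can bring them together.

The families $D_4^+$ and $D_4^-$ have 3 and 7 chambers respectively; see
\cite[Theorem 1]{V21}, where this case is credited to V.~D.~Sedykh. In each
family, two chambers are obtained by creating an oval at the solitary node of
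$x^2y\pm y^3+\sigma(x^2+2y^2)$, $\sigma=\pm1$. (A shift of $y$ puts this
polynomial in the family.) They differ by the sign inside the oval. The other
chambers are represented by curves with $a=0$ and without ovals. For $D_4^+$ take
$x^2y+y^3+1$. For $D_4^-$ write $x^2y-y^3=\ell_1\ell_2\ell_3$ with linear
$\ell_i$. Take the two polynomials $\ell_1\ell_2\ell_3\pm1$ and the three
polynomials $\ell_i(\ell_j\ell_k\pm1)$ in which the hyperbola misses the line.
These five curves join their six ends in five different ways. \quad $\Box$
\medskip

{\bf Adjoint and equisingular ideals.} Let $f$ be a reduced holomorphic germ at
$p\in\C^2$. Its {\it adjoint ideal} $I^{ad}_p$ consists of the germs $g$ such that
the form $g\,dx/f_y=-g\,dy/f_x$ is holomorphic on the normalization of the curve
$f=0$. It is classical that every holomorphic form on the normalization is
obtained in this way. For a node, $I^{ad}_p$ is the maximal ideal.

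The $\mu$-constant stratum in the base of the miniversal deformation of the curve
germ is smooth. Its tangent space is $I^{es}_p/(f,f_x,f_y)$, where $I^{es}_p$ is
an ideal, called the {\it equisingular ideal}; see \cite{Wa} and
\cite[\S II.2]{GLS}.
\medskip

{\sc Proposition 1} (see \cite{DH}, \cite[\S II.2]{GLS}). {\it At any singular
point $I^{es}_p\subset I^{ad}_p$. The number $\kappa_p=\dim I^{ad}_p/I^{es}_p$ is
$0$ exactly for the node, and is $1$ exactly for $A_2$, $A_3$ and $D_4$. In these
four cases $I^{es}_p=(f,f_x,f_y)$.} \quad $\Box$
\medskip

The list can be read off from the standard formulas for the two colengths. They
give $\kappa_p=\sum m_q-\phi-1$, where $m_q$ are the multiplicities of the
essential infinitely near points and $\phi$ is the number of free points among
them, $p$ included. In the families \eqref{models} the line $I^{ad}_p/I^{es}_p$ is
the $a$-axis.

\section{Proof of the main theorem}

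{\bf Adjoint forms.} Let $F\in V_d$ be reduced, $d\ge2$. Denote by
$X(F)\subset\CP^2$ the finite subscheme defined by the adjoint ideals at the {\it
real} singular points of $F$, and by $\kappa(F)$ the sum of $\kappa_p$ over these
points. Thus $F$ is nodal if and only if $\kappa(F)=0$. Let $A_e(F)\subset V_e$ be
the space of forms vanishing on $X(F)$, and put $A(F)=A_d(F)$.

We call a submanifold of the set of reduced forms {\it equisingular} if the number
of complex singular points and the sum of their Milnor numbers are constant on
it. Both functions are constructible. Hence any semialgebraic set of reduced forms
has a finite semialgebraic Whitney stratification with connected equisingular
strata, compatible with any given semialgebraic subsets. (For the facts on
semialgebraic sets used here and below see \cite{BCR}.)
\medskip

{\sc Lemma 2.} {\it (a) Any subscheme of $X(F)$ imposes independent conditions on
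the forms of any degree $e\ge d-2$.

(b) If $F$ lies on an equisingular submanifold $S$, then the codimension of
$A(F)\cap T_FS$ in $A(F)$ is at least $\min(\kappa(F),2)$.}
\medskip

{\it Proof.} Part (a) is classical. Let $\cJ$ be the sheaf of adjoint ideals at
all complex singular points, and $\nu$ the normalization of the curve. The exact
sequence
$$0\to\cO(e-d)\to\cJ(e)\to\nu_*\Omega^1(e-d+3)\to0$$
gives $H^1(\cJ(e))=0$ for $e\ge d-2$, and this implies (a).

Since also $H^2(\cJ(d-3))=0$, the sheaf $\cJ(d-1)$ is generated by global sections
\cite[Lecture 14]{Mu}. Choose an affine chart containing the singular points, and
consider the $\C[x,y]$-module $M=\bigoplus I^{ad}_p/I^{es}_p$, the sum being over
real singular points. The image $M_0$ of $H^0(\cJ(d-1))$ generates $M$. The image
of $A(F)\otimes\C$ contains $M_0+xM_0+yM_0$. If the last space has dimension
$\le1$, then $M_0$ is a submodule, so that $M_0=M$. Thus the map
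$A(F)\otimes\C\to M$ has rank at least $\min(\kappa(F),2)$.

By semicontinuity of the Milnor number, a form of $S$ close to $F$ has exactly one
singular point near each singular point of $F$, with the same Milnor number. So
the elements of $T_FS$ belong to all ideals $I^{es}_p$, and $A(F)\cap T_FS$ is
mapped to zero in $M$. \quad $\Box$
\medskip

Let $F$ be nodal and $e\equiv d \pmod 2$. We call $H\in V_e$ {\it admissible} for
$F$ if $H(p)=0$ at each crossing $p$, and $H(p)\cdot F\ge0$ near each solitary
node $p$. Here $p$ is regarded as a vector in $\R^3$. The admissible forms make up
a closed convex cone containing $A_e(F)$.
\medskip

{\sc Lemma 3.} {\it Let $F_n\to F$ in $V_d$, all these forms being reduced. After
passing to a subsequence, the following holds.

(a) For $e\ge d-2$, every element of $A_e(F)$ is a limit of elements of
$A_e(F_n)$.

(b) If the $F_n$ are nodal and $F=(x^2+y^2)G$, then $G$ is a limit of forms
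$G_n\in V_{d-2}$ admissible for $F_n$.}
\medskip

Part (a) is a form of the known semicontinuity of adjoint ideals, cf.\ \cite{DH}.
We prove it by a formula which also gives (b).
\medskip

{\it Proof.} The schemes $X(F_n)$ have bounded length, so we may assume that they
converge in the Hilbert scheme to some $X$. It is supported at real singular
points of $F$. Let us show that $X\subset X(F)$.

Let $p$ be a real singular point of $F$. Choose real affine coordinates $x,y$
centered at $p$, such that the line $x=0$ is not a component of $F$. Near the
closure of a suitable bidisc $B=\{|x|<2\rho,\ |y|<\rho'\}$, the functions $F$ and
$F_n$ (for large $n$) differ by units from monic polynomials $P$ and $P_n$ in $y$,
whose coefficients are holomorphic in $x$ and whose roots lie in $|y|<\rho'$. Here
$P_n\to P$, the polynomial $P(0,y)$ is a power of $y$, and the discriminant of $P$
vanishes only at $x=0$. Let $C,C_n\subset B$ be the curves $P=0$, $P_n=0$.

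Let $\lambda$ be a linear functional on $\cO_{X,p}$. The spaces of functions on
finite subschemes form a vector bundle over the Hilbert scheme. Hence there are
functionals $\lambda_n$ on the functions on $X(F_n)\cap B$ such that
$\lambda_n(g_n)\to\lambda(g)$ whenever holomorphic functions $g_n$ tend to $g$
uniformly near $p$. In particular, $\lambda$ annihilates the multiples of $P$. Put
\begin{equation}\label{theta}
\theta(x,y)=\lambda\left(\frac{P(x,y)-P(x,v)}{(y-v)(x-u)}\right),
\end{equation}
where $\lambda$ acts in the variables $(u,v)$. Define $\theta_n$ in the same way
from $\lambda_n$ and $P_n$. These are polynomials in $y$ with coefficients
meromorphic in $x$, and $\theta_n\to\theta$ uniformly on $r\le|x|\le\rho$ for any
$r>0$. For $g$ holomorphic in $B$ we have
\begin{equation}\label{res}
\lambda(g)=\frac1{2\pi i}\oint_{C\cap\{|x|=\rho\}}\theta\,\frac{g\,dx}{P_y},
\end{equation}
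and likewise for $\lambda_n$. Indeed, let $R$ be the Weierstrass remainder of $g$
modulo $P$. By Lagrange interpolation, summation over the sheets of $C$ turns the
integrand into $\lambda\bigl(R(x,v)/(x-u)\bigr)dx$. Cauchy's formula then gives
$\lambda(R)$, which equals $\lambda(g)$.

The functional $\lambda_n$ annihilates the functions adjoint to $C_n$. By
\eqref{res}, the residues of $\theta_n\omega$ therefore add up to zero for every
holomorphic form $\omega$ on the normalization of $C_n$. On this open Riemann
surface the jets of $\omega$ at finitely many points can be prescribed, so
$\theta_n$ has no poles on it. By the maximum principle the $\theta_n$ are
uniformly bounded on $C_n\cap\{|x|\le\rho\}$. Consequently $\theta$ is bounded on
$C\sm p$ near $p$, i.e.\ it is holomorphic on the normalization of $C$. Now
\eqref{res} shows that $\lambda$ annihilates $I^{ad}_p$. Thus $X\subset X(F)$.

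By Lemma 2(a), $X$ imposes independent conditions in degree $e\ge d-2$. So the
spaces of forms vanishing on $X(F_n)$ converge to the space of forms vanishing on
$X$. Taking real parts, we obtain:
\smallskip

$(*)$ {\it any element of $V_e$ vanishing on $X$ is a limit of elements of $V_e$
vanishing on $X(F_n)$. The same is true if we discard the parts of these schemes
lying in one of the bidiscs $B$.}
\smallskip

This proves (a). In the situation of (b), the factor $x^2+y^2$ is a unit at all
real points except $o=(0:0:1)$, so $G$ vanishes on $X\sm o$. Take $p=o$ and the
chart $z=1$, rotating the coordinates $x,y$ if necessary. We may assume that one
of the following two cases occurs for all $n$.
\smallskip

{\it Case 1: $C_n$ has finitely many real points.} Then $F_n$ does not change sign
on $B\cap\R^2$, and all its real nodes in $B$ are solitary. Passing to a
subsequence and changing all signs if necessary, we have $F_n\ge0$ there, and so
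$G(o)\ge0$. By Lemma 2(a) there is $H\in V_{d-2}$ which vanishes on $X(F)\sm o$
and has $H(o)=1$. By $(*)$, for any $\varepsilon>0$ the form $G+\varepsilon H$ is
a limit of forms vanishing at the real nodes of $F_n$ outside $B$. For large $n$
these forms are positive at the real nodes inside $B$, since those tend to $o$.
Thus they are admissible, and it remains to let $\varepsilon\to0$.
\smallskip

{\it Case 2: $C_n$ has infinitely many real points.} By $(*)$ it suffices to show
that $\lambda(G)=0$ for any functional $\lambda$ on $\cO_{X,o}$. Let $\theta_\beta$
be the limit of $\theta$ at $o$ along a branch $\beta$ of $C$. Write $\theta_\pm$
for the limits along the branches $y=\pm ix$, and let $F=wP$. The form $G\,dx/P_y$
equals $\pm w\,dx/(2ix)$ on these two branches and is zero on the others. By
\eqref{res},
$$\lambda(G)=w(o)\,(\theta_+-\theta_-)/(2i).$$
So we have to prove that $\theta_+=\theta_-$.

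Fix a small $r>0$. For large $n$ all zeros of the discriminant of $P_n$ lie in
$|x|<r$. The part of $C_n$ over $|x|=r$ then consists of circles close to those of
$C$, one for each branch. Let $\gamma_\pm$ be the circles corresponding to
$y=\pm ix$. Let $C_n'$ be $C_n\cap\{|x|\le r\}$ with the real nodes removed. We
claim that $\gamma_+$ and $\gamma_-$ lie in one connected component of $C_n'$.

Each irreducible component of $C_n$ meets $C_n'$ in a connected set. Any two
components intersect over $|x|<r$. Indeed, on $|x|=r$ the resultant of the
corresponding factors of $P_n$ is close to the resultant of two coprime factors of
$P$. The latter vanishes at $0$, and Rouch\'e's theorem applies. Now let $D$ be the
irreducible component containing $\gamma_+$; its conjugate $\bar D$ contains
$\gamma_-$. If $D=\bar D$, the claim is clear. Otherwise take a component $D_0$
with infinitely many real points. It is invariant under conjugation, so it differs
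from $D$ and $\bar D$. A real point of $D\cap D_0$ would lie on all three
components, which is impossible since $F_n$ is nodal. Hence $D$ meets $D_0$ at a
non-real point, and so does $\bar D$. This proves the claim.

The function $\theta_n$ is continuous on $C_n'$, even at the non-real singular
points. Indeed, $\lambda_n$ is a combination of evaluations at real nodes $(u,v)$.
The corresponding term of \eqref{theta} is holomorphic for $x\ne u$. Near a point
of $C_n$ with $x=u$, $y\ne v$ it coincides on $C_n$ with
$-P_n(x,v)/((x-u)(y-v))$, which is holomorphic because $P_n(u,v)=0$.

Finally, put $\Pi(t)=\prod_\beta(t-\theta_\beta)$. Take $\varepsilon>0$ so small
that distinct roots of $\Pi$ lie in distinct components of
$\{|\Pi|<\varepsilon\}$. If $r$ is small and then $n$ is large, $\theta_n$ maps
the circle corresponding to $\beta$ into the component containing $\theta_\beta$.
By the maximum principle $|\Pi(\theta_n)|<\varepsilon$ on all of $C_n'$. The claim
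now gives $\theta_+=\theta_-$. \quad $\Box$
\medskip

{\bf Normals to a chamber.} Let $Y$ be a subset of a Euclidean space and $F\in Y$.
A {\it tangent vector} to $Y$ at $F$ is a limit of vectors $(F_n-F)/r_n$ with
$F_n\in Y$, $r_n\to+0$. A {\it normal} to $Y$ at $F$ is the differential at $F$ of
a smooth function whose restriction to $Y$ has a local maximum at $F$. Subtracting
the squared distance to $F$, we can make this maximum strict. Equivalently, a
linear function $\eta$ is a normal if $\eta(F'-F)\le K\|F'-F\|^2$ for some $K$ and
all $F'\in Y$ close to $F$. A normal is nonpositive on tangent vectors.
\medskip

{\sc Lemma 4.} {\it (a) Let closed sets $Y_n$ converge to $Y$ in the sense of
Kuratowski. Then any normal to $Y$ at $F$ is a limit of normals to $Y_n$ at points
tending to $F$.

(b) {\rm (J.-M.~Bony \cite{Bo}.)} Let $Y$ be closed, and let all its normals at the
points of an open set $O$ annihilate a vector $v$. Then any segment in $O$ which is
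parallel to $v$ and meets $Y$ lies in $Y$.

(c) Let $Y\subset V_d$ be a semialgebraic set of reduced forms, such that the
normals at any $F\in Y$ annihilate $A(F)$. Let $\psi$ be a smooth function on an
open set $O\subset V_d$. Then, for almost all linear functions $\xi$, all points of
local minimum of $\psi+\xi$ on $Y\cap O$ are nodal forms.}
\medskip

{\it Proof.} (a) Take a function with a strict local maximum which defines the
normal, and maximize it on the intersection of $Y_n$ with a small closed ball
centered at $F$.

(b) Let $F\in Y\cap O$ and $\delta(t)=\dist(F+tv,Y)^2$. For small $t$ a point
$F'\in Y$ nearest to $F+tv$ lies in $O$, and the scalar product with $F+tv-F'$ is a
normal at $F'$. Hence $\delta(t+s)\le\delta(t)+s^2\|v\|^2$ for all small $s,t$. It
follows that $\delta=0$ near $t=0$. So $Y$ meets the segment in an open and closed
subset.

(c) Decompose the set of non-nodal forms of $Y$ into finitely many equisingular
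strata $S$. A normal at $F\in S$ annihilates $T_FS+A(F)$, and this space is
strictly larger than $T_FS$ by Lemma 2(b). Hence the semialgebraic set of pairs
$(F,\eta)$, where $F$ is non-nodal and $\eta$ is a normal at $F$, has dimension
less than $\dim V_d$. Every exceptional $\xi$ equals $-\eta-d\psi(F)$ for such a
pair, so these $\xi$ form a set of measure zero. \quad $\Box$
\medskip

{\sc Lemma 5.} {\it Let $U\subset V_d$, $d\ge2$, be a chamber without vanishing
ovals, and let $F$ be a reduced form in its closure $\overline U$.

(a) If $F$ is nodal, then every $H\in V_d$ admissible for $F$ is tangent to
$\overline U$ at $F$.

(b) In all cases, every normal to $\overline U$ at $F$ annihilates $A(F)$.}
\medskip

{\it Proof.} Suppose first that $\kappa(F)\le1$. By Proposition 1, all real
singular points of $F$ are nodes, except at most one point of type $A_2$, $A_3$ or
$D_4$. By Lemma 2(a) and the proof of Lemma 2(b), $V_d\otimes\C$ maps onto the sum
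of the algebras $\cO_p/(F,F_x,F_y)$ over these points. Thus the real miniversal
deformations of the points $p$ define a germ of submersion
$$\pi=(\pi_p):(V_d,F)\to\prod_p(\R^{\mu_p},0).$$
Near $F$ the set $\Sigma$ is the union of the preimages of their discriminants.
Since $F\in\overline U$, the chamber $U$ contains the germ of a set
\begin{equation}\label{prod}
\pi^{-1}\Bigl(\prod_p\Omega_p\Bigr),
\end{equation}
where $\Omega_p$ is a chamber of the deformation of $p$. No $\Omega_p$ has a
vanishing oval, for otherwise $U$ would have one.

If $p$ is a node, then $\Omega_p$ is a half-line and $d\pi_p(H)$ is a nonzero
multiple of $H(p)$. If this node is solitary, then $\Omega_p$ is the side on which
it disappears. The forms $H$ with $H(p)\ne0$ and $H(p)\cdot F\ge0$ near $p$ point
to this side. This proves (a), and also (b) for $\kappa(F)=0$.

If $p$ is not a node, then by Lemma 1 the open set $\Omega_p$ contains points with
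$a>0$ and points with $a<0$. Their orbits under the quasihomogeneous dilations lie
in $\Omega_p$, and approach the origin tangentially to the two halves of the
$a$-axis. Since $d\pi$ maps $A(F)$ into this axis, the whole space $A(F)$ consists
of tangent vectors to $\overline U$. This proves (b) for $\kappa(F)=1$.

In general, take a Whitney stratification of the set of reduced forms with
connected equisingular strata, compatible with $U$. We prove (b) by descending
induction on the dimension of the stratum $S$ containing $F$. We may assume that
$\kappa(F)\ge2$. Put $T=T_FS$ and $A=A(F)$.

The point $F\notin U$ lies in the closure of a stratum contained in $U$. By Thom's
isotopy lemma \cite[Part I, Chapter 1]{GM}, the slice $F+T^\perp$ contains points
$F_n\in U$ tending to $F$. Put $r_n=\|F_n-F\|$. Passing to a subsequence, we may
assume that the vectors $(F_n-F)/r_n$ converge to some $v\notin T$, and that the
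sets $(\overline U-F)/r_n$ converge to a closed set $Y$. This set contains $v$ and
consists of tangent vectors to $\overline U$ at $F$.

By Lemma 4(a), a normal to $Y$ at a point $c\notin T$ is a limit of normals to
$\overline U$ at points $F+r_nc_n$ with $c_n\to c$. For large $n$ these points do
not belong to $S$, so they lie in strata of greater dimension. By the induction
hypothesis and Lemma 3(a), our normal annihilates $A$.

By Lemma 2(b), the intersection of the affine space $v+A$ with $T$ is empty or has
codimension $\ge2$ in $v+A$. Hence any point of $(v+A)\sm T$ can be joined to $v$
by a broken line in this set. Lemma 4(b) now shows that $(v+A)\sm T\subset Y$, and
so $v+A\subset Y$. Any normal to $\overline U$ at $F$ is nonpositive on $Y$, hence
it vanishes on $A$. \quad $\Box$
\medskip

{\sc Proposition 2.} {\it A chamber $U\subset V_d$, $d\ge2$, without vanishing
ovals contains a form $QG$, where $Q$ is a positive definite quadratic form.}
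\medskip

Let us deduce the main theorem from this proposition. Let $U'\subset V_{d-2}$ be
the chamber of $G$. Then $Q\cdot U'\subset U$, and a vanishing oval of $U'$ would
give one of $U$. By induction, a chamber without vanishing ovals contains a form
$\pm R$ (for even $d$) or $\ell R$ (for odd $d$), where $R$ is a positive form and
$\ell\ne0$ is linear. The curves of such a chamber have no ovals, and part 1
follows.

If $d$ is odd, a curve with connected real part has no ovals. Its chamber has no
vanishing ovals, so it contains a form $\ell R$. The set of all these forms is
connected and does not meet $\Sigma$. This proves part 2 for odd $d$.

If $d$ is even, such a curve has a single oval, which vanishes by part 1. Up to
sign, its chamber therefore lies on the oval side of $\Sigma$ at some point of the
set $W$ of nonnegative forms with exactly one zero in $\RP^2$, this zero being
nondegenerate. The forms of $W$ with a given zero make up a convex set, and $SO(3)$
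acts transitively on $\RP^2$, so $W$ is connected. The chamber on the oval side is
locally constant along $W$. Hence it is unique, which proves part 2 for even $d$.
\medskip

{\it Proof of Proposition 2.} The proof has four steps.
\smallskip

{\it Step 1. A reduced form in $\overline U$ divisible by $x^2+y^2$.} Choose
$F\in U$ with nonsingular complex curve. Some real line meets this curve in $d$
distinct points, not all of them real. If the real part is empty, any generic line
will do. Otherwise take the tangent at a real point which is not a flex, and move
it slightly off this point to the appropriate side.

Choose real coordinates in which this line is $z=0$ and two of the intersection
points are $(1:\pm i:0)$. Put $Q_s=x^2+y^2+sz^2$. The forms $F(x,y,tz)$,
$0<t\le1$, belong to $U$. Their limit $F_0=F(x,y,0)\in\overline U$ is reduced and
is divisible by $Q_0$. Fix a closed ball $N$ centered at $F_0$ and consisting of
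reduced forms.
\smallskip

{\it Step 2. An estimate.} For a nodal $F\in N$ let $E(F)$ be the minimum of
$\|F-Q_0G\|$ over all $G\in V_{d-2}$ admissible for $F$. Put
$$\varepsilon(\delta)=\sup\{E(F):\ F\in N\text{ is nodal},\
\dist(F,Q_0V_{d-2})\le\delta\}.$$
This is a bounded semialgebraic function of $\delta>0$. By Lemma 3(b) and the
compactness of $N$, it tends to $0$ with $\delta$. Consequently there is
$\alpha\in(0,1)$ such that
\begin{equation}\label{hold}
\varepsilon(\delta)\le\delta^\alpha\quad\text{for all small }\delta>0.
\end{equation}

{\it Step 3. For some $s>0$ the set $\overline U\cap N$ contains a form divisible
by $Q_s$.} Suppose the contrary, and put $\varphi_s(F)=\dist(F,Q_sV_{d-2})$. The
minimum of $\varphi_s$ on $\overline U\cap N$ is a positive semialgebraic function
of $s$. So it is at least $s^m$ for some $m>0$ and all small $s>0$. On the other
hand, $\varphi_s(F_0)=O(s)$ as $s\to0$.

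On the open set $\{\varphi_s>0\}$ consider the smooth function
$$\psi_s(F)=\log\varphi_s(F)+(\log s)^2\,\|F-F_0\|^2+\xi_s(F-F_0).$$
Here $\xi_s$ is a linear function of norm $\le1$. By Lemmas 5(b) and 4(c) we can
choose it so that all points of local minimum of $\psi_s$ on the set of reduced
forms of $\overline U$ are nodal. Let $F_s$ be a point of minimum of $\psi_s$ on
$\overline U\cap N$. The inequality $\psi_s(F_s)\le\psi_s(F_0)$ gives
$$\varphi_s(F_s)=O(s),\qquad(\log s)^2\,\|F_s-F_0\|^2\le m\,|\log s|+O(1).$$
By the second estimate, $F_s$ lies in the interior of $N$ for small $s$, and
therefore is nodal. By the first, $F_s=Q_sG'_s+O(s)$ for some $G_s'\in V_{d-2}$.
The forms $G_s'$ are bounded, since multiplication by $Q_0$ is injective. Hence
$\dist(F_s,Q_0V_{d-2})=O(s)$.

By \eqref{hold} there is $G_s\in V_{d-2}$, admissible for $F_s$, with
$F_s-Q_0G_s=O(s^\alpha)$. The form
$$H_s=Q_sG_s-F_s$$
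is also admissible for $F_s$, and $\|H_s\|=O(s^\alpha)$. By Lemma 5(a) it is
tangent to $\overline U$ at $F_s$. Since
$\varphi_s(F_s+tH_s)=(1-t)\varphi_s(F_s)$ for $t<1$, the derivative of $\psi_s$ at
$F_s$ in the direction $H_s$ equals
$$-1+O\bigl(s^\alpha(\log s)^2\bigr).$$
For small $s$ it is negative, which contradicts the minimality of $F_s$.
\smallskip

{\it Step 4. From $\overline U$ to $U$.} Let $Q=Q_s$ be the positive definite form
found in Step 3. The semialgebraic set
$$Z=\{G\in V_{d-2}:\ QG\text{ is reduced and belongs to }\overline U\}$$
is nonempty and locally closed. We claim that it contains a nodal form. This is
clear for $d\le3$, so let $d\ge4$.

We first check that the normals to $Z$ at any $G_0\in Z$ annihilate $A(G_0)$. Let a
smooth function $k$ have a strict local maximum on $Z$ at $G_0$. Write each
$F\in V_d$ as $QF'+F''$, with $F''$ orthogonal to $QV_{d-2}$. Let $F_n$ be a point
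of maximum of
$$k(F')-n\|F''\|^2$$
on the intersection of $\overline U$ with a small closed ball centered at $QG_0$.
Then $F_n\to QG_0$. Since $Q$ has no real zeros, $A(G_0)=A_{d-2}(QG_0)$. By Lemma
3(a), along a subsequence any $H\in A(G_0)$ is a limit of forms
$H_n\in A_{d-2}(F_n)$. We have $QH_n\in A(F_n)$, so by Lemma 5(b) the differential
of $k$ at $F_n'$ annihilates $H_n$ for large $n$. In the limit, the differential of
$k$ at $G_0$ annihilates $H$.

Now fix $G_0\in Z$. For all small linear $\xi$ the function
$\|G-G_0\|^2+\xi(G)$ has a local minimum on $Z$. For almost all $\xi$ it is
attained at a nodal form $G$, by Lemma 4(c). This proves the claim.

The form $QG\in\overline U$ is then nodal too. By \eqref{prod}, the chamber $U$
contains $Q(G+tH)$ for all small $t>0$, provided that $H\in V_{d-2}$ has certain
prescribed nonzero signs at the real nodes. Such an $H$ exists by Lemma 2(a). This
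finishes the proof of Proposition 2 and of the main theorem. \quad $\Box$

\end{document}
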